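\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hT}{\widehat{T}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\clip}{clip}
\title[The isomorphism problem for {$[T,T^{-1}]$} systems]{Kakutani equivalence, a Dini condition, and the isomorphism problem for $[T,T^{-1}]$ systems}
\date{}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
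\end{center}
\begin{abstract}
We consider the skew products $S\rtimes_\tau T$ in which simple random walk drives an ergodic automorphism $T$. They all have entropy $\log 2$, and Austin proved that the entropy of $T$ is an isomorphism invariant within this family.

We determine exactly when two such systems with positive entropy fibers are isomorphic. This happens if and only if, after possibly inverting one of them, the fibers are towers over a common transformation $U$ whose roof functions differ by a function $f$ with even values, and the ergodic sums $f_n$ of $f$ under $U$ satisfy $\sum_{n\neq0}|f_n|/n^2<\infty$ almost everywhere.

In particular the skew product remembers the even Kakutani class of its fiber up to inversion. It does not remember the isomorphism class: Kalikow's system arises from continuum many non-isomorphic fibers.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be the shift on $Y=\{-1,1\}^\Z$ with the uniform Bernoulli measure $\nu$, and let $\tau(y)=y(0)$. To each ergodic automorphism $T$ of a standard probability space $(X,\mu)$ one associates the automorphism $S\rtimes_\tau T$ of $(Y\times X,\nu\times\mu)$ given by
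\[(y,x)\mapsto (Sy,T^{\tau(y)}x).\]
This is the $[T,T^{-1}]$ system, or random walk in random scenery, with fiber $T$. When $T$ is the uniform Bernoulli shift on two symbols we call it Kalikow's system. It is a $K$-automorphism, and Kalikow \cite{Ka} showed that it is not loosely Bernoulli.

The entropy of $S\rtimes_\tau T$ is $\log 2$ whatever the fiber is, so it does not help with the basic question about this family.
\begin{question}\label{q}
For which pairs $T_1,T_2$ are $S\rtimes_\tau T_1$ and $S\rtimes_\tau T_2$ isomorphic?
\end{question}
Previous work has concentrated on the necessary condition $h(T_1)=h(T_2)$. It was obtained for one-sided bases by Heicklen, Hoffman and Rudolph \cite{HHR} and by Ball \cite{Ba}, for isomorphisms that respect the base by Aaronson \cite{Aa}, and for arbitrary isomorphisms by Austin \cite{Au14}. Carrasco-Vargas \cite{CV25} proved a topological counterpart by means of slow entropy.

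The obvious sufficient condition is flip isomorphism, meaning that $T_1$ is isomorphic to $T_2$ or to $T_2^{-1}$. If the walk is generated by an irrational rotation instead of a Bernoulli shift, this condition is also necessary \cite{CV26}. For the random walk it is not necessary among fibers of entropy zero, since irrational rotations in the fiber give Bernoulli skew products \cite{AS}. For fibers of positive entropy we are not aware of an earlier result that substantially narrows the gap between equality of entropy and flip isomorphism.

In this work we answer Question \ref{q} for all fibers of positive entropy.

\subsection{Results}
Let $U$ be an ergodic aperiodic automorphism of $(A,\mu_0)$. For an integrable function $\rho\colon A\to\{1,2,\dots\}$, let $U^\rho$ be the tower over $U$ with roof $\rho$, and let $\rho^n$, $n\in\Z$, be the ergodic sums of $\rho$.
\begin{definition}\label{def:dini}
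We call $(U,\rho_1,\rho_2)$ a \textbf{tower pair} if $\int\rho_1\,d\mu_0=\int\rho_2\,d\mu_0$ and $\rho_1\equiv\rho_2\pmod 2$. Two automorphisms $T_1,T_2$ are \textbf{Dini equivalent} if there is a tower pair with $T_1\cong U^{\rho_1}$, $T_2\cong U^{\rho_2}$ and
\begin{equation}\label{dini}
\sum_{n\neq0}\frac{|\rho_2^n(a)-\rho_1^n(a)|}{n^2}<\infty\quad\text{for almost every }a\in A.
\end{equation}
\end{definition}
Being towers over a common base with roofs of equal mean is the classical relation of even Kakutani equivalence \cite{ORW}. In that situation $|\rho_2^n-\rho_1^n|/|n|\to0$ by the ergodic theorem, and \eqref{dini} is a Dini condition on the rate. The congruence reflects the fact that the walk has period two. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $T_1$ and $T_2$ be ergodic automorphisms with positive, possibly infinite, entropy. Then $S\rtimes_\tau T_1$ and $S\rtimes_\tau T_2$ are isomorphic if and only if $T_1$ is Dini equivalent to $T_2$ or to $T_2^{-1}$.
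\end{theorem}

It is the combination of two more precise statements. We regard $A$ as a subset of each tower over it.
\begin{definition}
Let $(U,\rho_1,\rho_2)$ be a tower pair and $T_k=U^{\rho_k}$. An isomorphism $\Phi$ from $S\rtimes_\tau T_1$ to $S\rtimes_\tau T_2$ is \textbf{fibered} if for almost every $(y,a)\in Y\times A$ and every $s\in\Z$ we have $\Phi(y,T_1^sa)=(y',T_2^{s'}a)$ for some $y'\in Y$ and some $s'\equiv s\pmod2$.
\end{definition}
No condition is imposed on $y'$, which may depend on both $y$ and the point of the fiber. Note also that the flip $(y,x)\mapsto(-y,x)$ is an isomorphism from $S\rtimes_\tau T$ to $S\rtimes_\tau T^{-1}$.

\begin{theorem}\label{thm:rigid}
Let $T_1$ and $T_2$ be ergodic with positive entropy, and let $\Phi$ be any isomorphism from $S\rtimes_\tau T_1$ to $S\rtimes_\tau T_2$. After possibly composing $\Phi$ with the flip and replacing $T_2$ by $T_2^{-1}$, one can represent $T_1$ and $T_2$ by a tower pair for which $\Phi$ is fibered.
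\end{theorem}

The second statement has no hypothesis on entropy.
\begin{theorem}\label{thm:rate}
Let $(U,\rho_1,\rho_2)$ be a tower pair and $T_k=U^{\rho_k}$.
\begin{enumerate}
\item If there is a fibered isomorphism from $S\rtimes_\tau T_1$ to $S\rtimes_\tau T_2$, then \eqref{dini} holds.
\item If \eqref{dini} holds, then $S\rtimes_\tau T_1$ and $S\rtimes_\tau T_2$ are isomorphic.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Among ergodic fibers of positive entropy, the isomorphism class of $S\rtimes_\tau T$ determines the even Kakutani class of $T$ up to inversion. In particular it determines whether $T$ is loosely Bernoulli.
\end{corollary}
By Abramov's formula the even Kakutani class determines the entropy, but it contains much more information. In Section \ref{sec:examples} we exhibit $K$ fibers of equal entropy with non-isomorphic skew products. We also exhibit continuum many non-isomorphic fibers, none of them weakly mixing, whose skew product is Kalikow's system.

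Several ideas in the proofs come from earlier work. Counting walks along Cantor-like sets of times goes back to Kalikow \cite{Ka}. Austin \cite{Au14} combined it with the observation that the past and the future of the walk read a common piece of scenery, and we use both ideas for Theorem \ref{thm:rigid}. Part (2) of Theorem \ref{thm:rate} uses a coupling from large scales to small ones, as in \cite{KMT}, and markers and fillers, as in \cite{KS}. See \cite{AK} for isomorphisms between random walks as infinite measure preserving systems. Its last step relies on theorems of Thouvenot \cite{Th75,Th08} and on Austin's weak Pinsker theorem \cite{Au18}.

\begin{remark}
We only treat simple random walk in the base, and we do not classify the systems with fibers of entropy zero. We also leave open whether two automorphisms represented by some tower pair can always be represented by another one satisfying \eqref{dini}.
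\end{remark}

\section{Preliminaries}\label{sec:prelim}
We abbreviate $\hT=S\rtimes_\tau T$. It is ergodic by Kakutani's random ergodic theorem. The symbol $\avg$ denotes the average over a finite set. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Towers}
The ergodic sums of $\rho$ are defined by $\rho^0=0$ and $\rho^{n+1}=\rho^n+\rho\circ U^n$, $n\in\Z$. The tower $T=U^\rho$ acts on $\{(a,s):0\le s<\rho(a)\}$, with the normalized product of $\mu_0$ and counting measure, and $T^{\rho^n(a)}a=U^na$. For a tower pair we write
\[\bar\rho=\int\rho_k\,d\mu_0,\qquad \chi_n=\rho_2^n-\rho_1^n\in2\Z.\]

\subsection{Simple random walk}
A path is a map $w\colon\Z\to\Z$ with $|w_{t+1}-w_t|=1$. The ergodic sums $(\tau^t(y))_{t\in\Z}$ form a two-sided simple random walk under $\nu$. Besides the central and local limit theorems and the usual maximal inequalities, we use the following standard bounds for $P_n(s)=\nu(\tau^n=s)$:
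\begin{gather}
P_n(s)\le Cn^{-1/2},\qquad |P_n(s+2)-P_n(s)|\le Cn^{-1},\label{llt}\\
\Big|\log\frac{P_n(s+2)}{P_n(s)}\Big|\le C\,\frac{1+|s|}{n}\qquad\text{if }s\equiv n\ (\mathrm{mod}\ 2)\text{ and }|s|+2\le n/2.\label{ratio}
\end{gather}
Let $t_k(y)$ be the time of the $k$-th return of $\tau^t(y)$ to $0$, and let $\sigma y=S^{t_1(y)}y$. The map $\sigma$ shifts the i.i.d.\ sequence of excursions of the walk. It therefore preserves $\nu$ and is mixing. Moreover $\hT^{t_k(y)}(y,x)=(\sigma^ky,x)$.

\subsection{Cancelling a Bernoulli factor}
Let $\mathbf B$ be the Bernoulli shift on $[0,1]^\Z$ with the product of Lebesgue measures.
\begin{proposition}\label{cancel}
Let $G_1,G_2$ be ergodic automorphisms with the same finite entropy. If $G_1\times\mathbf B\cong G_2\times\mathbf B$, then $G_1\cong G_2$.
\end{proposition}
\begin{proof}
We combine three known results, in which $G,G_1,G_2$ are ergodic of finite entropy.
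\begin{enumerate}
\item[(a)] A finite entropy factor of $G\times\mathbf B$ that contains the first coordinate is isomorphic to the product of $G$ and a possibly trivial Bernoulli shift \cite{Th75}. Infinite entropy of $\mathbf B$ is allowed because a limit of relatively finitely determined partitions is relatively finitely determined.
\item[(b)] If $G_1,G_2$ have the weak Pinsker property and $G_1\times B\cong G_2\times B$ for a Bernoulli shift $B$ of finite entropy, then $G_1\cong G_2$ \cite{Th08}.
\item[(c)] Every ergodic automorphism has the weak Pinsker property \cite{Au18}.
\end{enumerate}
Identify $G_1\times\mathbf B$ with $G_2\times\mathbf B$, and apply (a) twice to the factor generated by $G_1$ and $G_2$. This gives $G_1\times B'\cong G_2\times B''$ for Bernoulli shifts of the same finite entropy. They are isomorphic by Ornstein's theorem \cite{Or}, and (b) and (c) apply.
\end{proof}

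\section{Rigidity of isomorphisms and proof of Theorem \ref{thm:rigid}}
Fix $T_1,T_2,\Phi$ as in Theorem \ref{thm:rigid}, and let $\PP=\nu\times\mu_1$. For $z=(y,x)$ write $\Phi(z)=(y'(z),x'(z))$ and $w'_t(z)=\tau^t(y'(z))$. We first show that the orbit of $x'$ depends only on $x$. Then we show that the resulting correspondence between orbits is asymptotically an isometry.

\subsection{A sparse set of times}
Fix an integer $m\ge2$. For $r\ge1$ put $N=N_r=4^r$, $n=n_r=2m^2N^2$ and
\[\mathcal C=\mathcal C_r=\Big\{2m^2\Big(b\,8^r+\sum_{i<r}a_i8^i\Big):a_i\in\{0,1\},\ 0\le b<2^r\Big\}.\]
This is a subset of $[0,n)$ with $N$ elements. A cell is an interval $[km,(k+1)m)$. For a path $w$ and integers $u,v\in[n,2n)$, let $Q$ be the number of cells visited by $w$ both at a time in $u+\mathcal C$ and at a time in $-v-\mathcal C$. Given $D$, call $t\in u+\mathcal C$ crowded if $|w_s-w_t|<2m$ for more than $D$ times $s\in u+\mathcal C$. Let $Q'$ be the number of crowded times.

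We write $\avg^{(i)}$ for the average in which $r$ is uniform in $[2^i,2^{i+1})$ and then $u,v$ are uniform in $[n_r,2n_r)$.

\begin{proposition}\label{cantor}
There are positive constants $C,D,\kappa$, independent of $m$, such that:
\begin{enumerate}
\item Paths with $w_0=0$ have at most $m^{CN}$ different restrictions to $u+\mathcal C$, and likewise to $-v-\mathcal C$.
\item Almost every path of simple random walk satisfies, for all large $i$,
\[\avg\nolimits^{(i)}Q/N\ge0.9\kappa,\qquad\avg\nolimits^{(i)}Q'/N\le0.2\kappa.\]
\end{enumerate}
\end{proposition}
\begin{proof}
The gaps of $\mathcal C$ fall into classes $0\le i\le r$, where class $i$ has at most $N2^{-i}$ gaps, each of length at most $2m^28^i$. So the number in (1) is at most $(4n+1)\prod_i(4m^28^i+1)^{N2^{-i}}\le m^{CN}$.

Sorting the points $s\ne t$ of $\mathcal C$ by the highest digit at which they differ from $t\in\mathcal C$ gives
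\begin{equation}\label{energy}
\sum_{s\ne t}m|s-t|^{-1/2}\le\sum_{i<r}2^i8^{-i/2}+2^{r+1}8^{-r/2}\sum_{1\le b<2^r}b^{-1/2}\le C.
\end{equation}
Consider the number of visits, at times in $u+\mathcal C$, to a cell with $|k|\le N$. Its mean is at least $c$ by the local limit theorem, and its second moment is at most $C$ by \eqref{llt} and \eqref{energy}. So the cell is visited with probability at least $c$. The past and the future are independent, and hence $\EE Q\ge\kappa N$ for an absolute $\kappa>0$. By \eqref{llt}, \eqref{energy} and Markov's inequality, $\EE Q'\le\kappa N/10$ for an absolute $D$.

The averages of $Q/N$ and $Q'/N$ over $u,v$ take values in $[0,1]$ and depend only on $(w_t)_{n_r\le|t|\le3n_r}$. For $r'>r$, conditioning on the walk during $[-3n_r,3n_r]$ changes the law of $(w_{-n_{r'}},w_{n_{r'}})$ by at most $C\sqrt{n_r/n_{r'}}=C4^{r-r'}$ in expected total variation. This bounds the covariance between scales $r$ and $r'$. The two averages in (2) thus have variance $O(2^{-i})$, and the Borel--Cantelli lemma finishes the proof.
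\end{proof}

\subsection{The orbit of $x'$ depends only on $x$}
\begin{proposition}\label{orbit}
There are measurable maps $\phi\colon X_1\to X_2$ and $g\colon Y\times X_1\to2\Z$ such that $x'(y,x)=T_2^{g(y,x)}\phi(x)$ almost everywhere.
\end{proposition}
\begin{proof}
By Sinai's theorem \cite{Si}, $T_2$ has a nontrivial i.i.d.\ factor on $\{0,1\}^\Z$. Let $\omega(z)$ be the image of $x'(z)$ in it, and let $\beta<1$ be the larger of the two symbol probabilities. Then $\omega(\hT_1^tz)_k=\omega(z)_{k+w'_t(z)}$.

\emph{Patterns.} Consider $u,v\in[n,2n)$ and three paths $w,\hat w,\tilde w$ that vanish at time $0$. Select some cells, and for each selected cell $[km,(k+1)m)$ select times $t\in u+\mathcal C$ and $s\in-v-\mathcal C$ at which $\hat w$ is in that cell. Form the pair
\begin{equation}\label{pair}
(p,q)=(km+\tilde w_t-\hat w_t,\ km+w_s-\hat w_s).
\end{equation}
A set of pairs obtained in this way is an $r$-pattern if at least $\kappa N/(2D)$ cells were selected and the corresponding intervals $[p,p+m)$ are disjoint. A pattern is determined by $u,v$, four restrictions of paths, and two subsets of $\mathcal C$. Hence there are at most $m^{CN}$ patterns, with $C$ independent of $m$.

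Say that a pattern occurs in $\omega$ if for some $d$ with $10n\le|d|\le n^5$, and for each of its pairs, $\omega$ shows the same word on $d+[p,p+m)$ and on $[q,q+m)$. All the intervals $[p,p+m)$ and $[q,q+m)$ lie in $[-4n,4n]$. So the probability that some $r$-pattern occurs is at most $2n^5m^{CN}\beta^{m\kappa N/(2D)}$. Fix $m$ so large that this is at most $2n^5e^{-N}$. Then almost surely no $r$-pattern occurs for large $r$.

\emph{A good set.} Let $f(z)=\omega(z)|_{(-m,m)}$. Choose $M$ and a function $f_0$ of $x$ and $y|_{[-M,M]}$ with $\PP(f\ne f_0)<\kappa/200$. Call $t$ wrong for $z$ if $f(\hT_1^tz)\ne f_0(\hT_1^tz)$. Let $\delta>0$. By Proposition \ref{cantor} and the ergodic theorem, there are $i_0$ with $n_{2^{i_0}}>M$ and a set $G$ with $\PP(G)>1-\delta$ such that for $z\in G$:
\begin{enumerate}
\item[(a)] $w'(z)$ satisfies the inequalities of Proposition \ref{cantor}(2) for all $i\ge i_0$;
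\item[(b)] for $r\ge2^{i_0}$, at most $\kappa n_r/20$ times in $[-3n_r,3n_r]$ are wrong for $z$;
\item[(c)] for $r\ge2^{i_0}$, no $r$-pattern occurs in $\omega(z)$.
\end{enumerate}

\emph{Removing excursions.} Fix $\ell\ge1$. For $z=(y,x)$ let $\tilde z=(\sigma^\ell y,x)$. Let $\hat z=(\hat y,x)$, where $\hat y$ agrees with $y$ at negative coordinates and with $\sigma^\ell y$ at the others. Each of the three points has law $\PP$. Put $d=w'_{t_\ell(y)}(z)$. This number is even, and $\omega(\tilde z)$ is $\omega(z)$ shifted by $d$. We claim that
\begin{equation}\label{tight}
z,\hat z,\tilde z\in G\quad\Longrightarrow\quad|d|<d_0:=10n_{2^{i_0+1}}.
\end{equation}
Suppose not, and take the largest $i$ with $10n_{2^{i+1}}\le|d|$. Then $i\ge i_0$, and $10n_r\le|d|\le n_r^5$ for every $r\in[2^i,2^{i+1})$. Let $w,\hat w,\tilde w$ be the paths $w'(z),w'(\hat z),w'(\tilde z)$.

Discard the times in $u+\mathcal C$ that are crowded for $\tilde w$ or wrong for $\hat z$ or $\tilde z$. Discard the times in $-v-\mathcal C$ that are wrong for $\hat z$ or $z$. By (a) and (b), the number of discarded times divided by $N$ has $\avg^{(i)}$ at most $0.35\kappa$. By (a) for $\hat z$, there are therefore $r,u,v$ and at least $\kappa N/2$ cells, each visited by $\hat w$ at remaining times $t\in u+\mathcal C$ and $s\in-v-\mathcal C$.

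Since $t>M$ and $s<-M$, we have $f_0(\hT_1^t\hat z)=f_0(\hT_1^t\tilde z)$ and $f_0(\hT_1^s\hat z)=f_0(\hT_1^sz)$. These times are not wrong, so the same equalities hold for $f$. Thus, with $(p,q)$ as in \eqref{pair}, the word of $\omega(\hat z)$ on the cell equals both the word of $\omega(\tilde z)$ on $[p,p+m)$ and the word of $\omega(z)$ on $[q,q+m)$. The times $t$ are not crowded, so each interval $[p,p+m)$ meets at most $D$ of these intervals, itself included. We can keep $\kappa N/(2D)$ or more disjoint ones. This gives an $r$-pattern occurring in $\omega(z)$, contrary to (c), and \eqref{tight} follows.

\emph{Conclusion.} Let $\mathcal P$ be a finite partition of $X_2$. Let $E$ be the set of $(y,\tilde y,x)$ such that $x'(\tilde y,x)$ and $T_2^dx'(y,x)$ lie in the same atom of $\mathcal P$ for some even $d$ with $|d|<d_0$. By \eqref{tight}, $\PP((y,\sigma^\ell y,x)\in E)\ge1-3\delta$ for every $\ell$. For fixed $x$ the set $E$ is a finite union of rectangles in $Y\times Y$, and $\sigma$ is mixing. Hence $(\nu\times\nu\times\mu_1)(E)\ge1-3\delta$.

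Let $\mathcal P$ increase to the partition into points, and then let $\delta\to0$. For almost every triple, $x'(y,x)$ and $x'(\tilde y,x)$ lie in the same $T_2^2$-orbit. By Fubini's theorem we can take $\phi(x)=x'(\tilde y,x)$ for one suitable $\tilde y$.
\end{proof}

\subsection{The cocycle of $\phi$}
The map $\phi$ sends orbits into orbits, and $\phi_*\mu_1\ll\mu_2$. As $T_2$ is aperiodic, the relation $\phi(T_1^kx)=T_2^{\psi(x,k)}\phi(x)$ defines a cocycle $\psi$ over $T_1$. Computing $x'(\hT_1^tz)$ in two ways gives
\begin{equation}\label{cohom}
w'_t(z)=\psi(x,\tau^t(y))+g(\hT_1^tz)-g(z).
\end{equation}
In particular $\psi(x,k)\equiv k\pmod2$. Proposition \ref{orbit} applied to $\Phi^{-1}$ gives a map $\phi'\colon X_2\to X_1$ which sends orbits into orbits, and such that $\phi'(x'(z))$ is in the orbit of $x$.

\begin{proposition}\label{linear}
There is $\varepsilon\in\{-1,1\}$ such that for almost every $x$ and every $\delta>0$,
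\[|\{k\in[-n,n]:|\psi(x,k)-\varepsilon k|>\delta n\}|=o(n).\]
\end{proposition}
\begin{proof}
The variables $y'$ and $x'$ are independent, and $x=T_1^j\phi'(x')$ for some $j$. So the law of $(y',x)$ is dominated by $\nu\times\sum_j(T_1^j\phi')_*\mu_2$. Consequently the law of $y'$ given $x$ is absolutely continuous with respect to $\nu$. The central limit theorem persists under such a change of measure, as one sees by approximating the density by a function of finitely many coordinates.

Fix a typical $x$. By the ergodic theorem and dominated convergence, $\nu\{y:|g(\hT_1^t(y,x))|>t^{1/4}\}$ tends to zero in Ces\`aro mean, and hence along a set of density one. In this set choose $s=s(n)\sim n^2$, with a prescribed parity, and $t=t(n)\sim4n^2$. By \eqref{cohom}, the pair $(\psi(x,\tau^s)/\sqrt s,\psi(x,\tau^t)/\sqrt t)$ converges in law to a pair $(Z,Z')$ of standard Gaussian variables with correlation $1/2$.

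Add independent variables, uniform on $(-1,1)$, to $\tau^s$ and $\tau^t$, and divide by $\sqrt s$ and $\sqrt t$. By the local limit theorem, this pair converges to $(Z,Z')$ in total variation. Let $f_n,f'_n$ be the step functions that send its two coordinates to $\psi(x,\tau^s)/\sqrt s$ and $\psi(x,\tau^t)/\sqrt t$. Then $(f_n(Z),f'_n(Z'))$ converges in law to $(Z,Z')$. After truncating $f_n,f_n'$ at a level that tends to infinity slowly, the first and second moments converge too.

Let $a_k,b_k$ be the coefficients of the truncated functions in the orthonormal Hermite basis. Then $a_0,b_0\to0$ and $\sum_k|a_kb_k|\le1+o(1)$. Mehler's formula gives
\[\tfrac12+o(1)=\sum_k2^{-k}a_kb_k\le\tfrac12a_1b_1+\tfrac14(1-|a_1b_1|)+o(1).\]
So $a_1b_1\to1$. Thus there are signs $\varepsilon_n$ such that $f_n(Z)-\varepsilon_nZ$ and $f_n'(Z')-\varepsilon_nZ'$ tend to zero in probability. We may use the same $t(n)$ for both parities of $s(n)$, so the sign does not depend on the parity.

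This proves the assertion with $\varepsilon_n$ in place of $\varepsilon$. Comparing $n$ with $n+1$ shows that $\varepsilon_n$ is eventually constant. By the cocycle identity the limit is a $T_1$-invariant function of $x$, and so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Using the flip we may assume $\varepsilon=1$. Since $\phi'\phi(x)$ is in the orbit of $x$, the map $\phi$ is injective on a set of positive measure. Choose a subset $A$ of it, of positive measure, and $n_0$, with two properties. First, for $x\in A$, $n\ge n_0$ and $\delta=1/10$, the set in Proposition \ref{linear} has fewer than $n/10$ elements. Second, all return times to $A$ exceed $n_0$.

If $x$ and $T_1^nx$ are in $A$ and $n>0$, we can find $k\in[0,n]$ such that $k$ is not exceptional for $x$ and $k-n$ is not exceptional for $T_1^nx$. Then
\[\psi(x,n)=\psi(x,k)-\psi(T_1^nx,k-n)\ge4n/5>0.\]
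So $\phi|_A$ preserves the order along orbits. It sends distinct orbits to distinct orbits, because of $\phi'$. Hence it conjugates the map $U$ induced by $T_1$ on $A$ to the map induced by $T_2$ on $\phi(A)$. It carries the normalized measure on $A$ to an absolutely continuous invariant probability, which by ergodicity is the normalized measure on $\phi(A)$.

Thus $T_1$ and $T_2$ are towers over $U$. The roof $\rho_1$ is the return time to $A$, and $\rho_2^n(a)=\psi(a,\rho_1^n(a))$. In particular the roofs are congruent modulo $2$. The numbers $\rho_1^n(a)$ have positive density, so Proposition \ref{linear} and the ergodic theorem force $\int\rho_1=\int\rho_2$. Finally $x'(y,T_1^sa)=T_2^{g+\psi(a,s)}\phi(a)$ with $g$ even, and so $\Phi$ is fibered.
\end{proof}

\section{Proof of Theorem \ref{thm:rate}, part (1)}
Fix a tower pair and a fibered isomorphism $\Phi$. In this section $c,C$ depend only on $\bar\rho$. We must show that $\sum_j\epsilon_j<\infty$ almost everywhere, where
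\[\epsilon_j(a)=4^{-j}\sum_{2^j<|L|\le2^{j+1}}|\chi_L(a)|.\]

\subsection{Sketch of the proof}
Number the columns of the towers along an orbit, and record the column occupied by each of the two walks. The two resulting sequences stay close to each other most of the time. In time blocks of length $4^j$ we compare two quantities: the extent to which the walk lies on both sides of column $0$, and the time it spends between columns $0$ and $L\approx2^j$. The ratio of their means is essentially inversely proportional to $\rho_k^L$. So the closeness of the sequences gives a bound on $|\chi_L/L|$.

The difficulty is to make these bounds summable in $j$. A stretch of time during which the walks disagree affects many scales. We use trimmed averages to remove its effect on much longer blocks, and clipped sums to remove its effect on much shorter ones. The total error over all scales is then bounded, for any two sequences (Proposition \ref{determ}). It remains to check that the clipping has little effect on the means (Propositions \ref{rare} and \ref{centering}).

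\subsection{Lifting $\Phi$ to paths}
Let $\m_*$ be the infinite measure on paths under which $w_0$ is distributed by counting measure and the increments have law $\nu$. It is invariant under translations, time shifts and time reversal. Let $\m$ be its restriction to $\{w_0\text{ even}\}$.

For $a\in A$ let $\pi_a^kw$ be the sequence $\gamma$ defined by $\rho_k^{\gamma_t}(a)\le w_t<\rho_k^{\gamma_t+1}(a)$. Thus $\gamma_t\ge b$ if and only if $w_t\ge\rho_k^b(a)$, and $|\gamma_t|\le|w_t|$.

Send $(a,w)$ to the point of $Y\times X_k$ formed by the increments of $w$ and by $T_k^{w_0}a$. This is the quotient map for the $\Z$-action
\[(a,w)\mapsto(U^ua,\ w-\rho_k^u(a)),\qquad u\in\Z.\]
The action preserves $\mu_0\times\m_*$ and replaces $\gamma$ by $\gamma-u$. The set $\{\gamma_0=0\}$ is a fundamental domain of mass $\bar\rho$.

Since $\Phi$ is fibered, it lifts to a measure preserving bijection $(a,w)\mapsto(a,\Phi_aw)$ which intertwines the two actions. For almost every $a$, the map $\Phi_a$ commutes with time shifts and preserves $\m_*$ and $\m$. We write
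\[w^1=w,\qquad w^2=\Phi_aw,\qquad\gamma^k=\pi_a^kw^k.\]
Summing over translates of the fundamental domain gives, for measurable $E\ge0$,
\begin{equation}\label{transport}
\iint E(\gamma^1,\gamma^2)\,d\m\,d\mu_0\le\bar\rho\sup_{\gamma,\gamma'}\sum_{u\in\Z}E(\gamma-u,\gamma'-u).
\end{equation}
We also have, for almost every $a$ and uniformly in $t$,
\begin{equation}\label{close}
\m_*(|w_t^1|\le n,\ |w_t^2|>2n)=o(n).
\end{equation}
Indeed, we may take $t=0$. The difference $\gamma_0^2-\gamma_0^1$ descends to a function $G$ on $Y\times X_1$. Since $\rho_k^u(a)\sim\bar\rho u$, for fixed $M$ and large $n$ the event in \eqref{close} requires $|G|>M$. Apply the ergodic theorem to $x\mapsto\nu(|G(\cdot,x)|>M)$, and let $M\to\infty$.

\subsection{Trimmed averages}
A block of level $l\ge0$ is an integer interval $[i4^l,(i+1)4^l)$. Put
\[\alpha(d)=10^{-4}2^{-d/200},\qquad\varphi_\alpha(p)=\min\Big\{1,\frac{(p-\alpha)_+}{1-2\alpha}\Big\}.\]
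Then $\sum_{d\ge0}\alpha(d)<1/10$ and $\prod_{d\ge0}(1-2\alpha(d))^{-1}<2$.

For $\xi\in\{0,1\}^\Z$ and a block $V$ of level $l\le K$ we define $p_V^K(\xi)$ recursively. Set $p_{\{t\}}^K(\xi)=\xi_t$, and
\[p_V^K(\xi)=\varphi_{\alpha(K-l)}\big(\avg_Wp_W^K(\xi)\big),\]
where $W$ runs over the four blocks of level $l-1$ in $V$.

\begin{proposition}\label{trim}
Let $V$ have level $l\le K$.
\begin{enumerate}
\item The function $p_V^K$ is monotone, takes the values $0$ and $1$ on the corresponding constant words, and satisfies $|p_V^K(\xi)-\avg_{t\in V}\xi_t|\le1/10$.
\item The difference $|p_V^K(\xi)-p_V^K(\xi')|$ is at most twice the proportion of $t\in V$ such that $p_W^K(\xi)\ne p_W^K(\xi')$ for every block $W$ with $t\in W\subset V$. In particular it is at most $2\avg_{t\in V}|\xi_t-\xi'_t|$.
\item Let $K'\ge K+400$. If $p_V^{K'}(\xi)<\alpha(K'-l)$, then $p_V^K(\xi)=0$. If $p_V^{K'}(\xi)>1-\alpha(K'-l)$, then $p_V^K(\xi)=1$.
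\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from monotonicity of $\varphi_\alpha$ and $|\varphi_\alpha(p)-p|\le\alpha$. Let $C_l=\prod_{1\le i\le l}(1-2\alpha(K-i))^{-1}<2$. Since $\varphi_\alpha$ is $(1-2\alpha)^{-1}$-Lipschitz, (2) follows by induction with $C_l$ in place of $2$.

For (3), write $\alpha=\alpha(K-l)$ and $\alpha'=\alpha(K'-l)\le\alpha/4$. We have $\varphi_\alpha(\lambda p)\le\frac{\lambda}{1-2\alpha}\varphi_{\alpha'}(p)$ for $1\le\lambda\le2$. By induction $p_V^K\le C_l\,p_V^{K'}$. If $p_V^{K'}<\alpha'$ and $l\geq1$, then $\avg_Wp_W^{K'}<2\alpha'$. So $\avg_Wp_W^K<4\alpha'\le\alpha$, and $p_V^K=0$. The case $l=0$ is trivial. The second assertion follows because $\varphi_\alpha(1-p)=1-\varphi_\alpha(p)$.
\end{proof}
For an integer sequence $\gamma$ and $b\in\Z$, let $p_V^K(\gamma,b)$ be the value of $p_V^K$ on $(\one_{\gamma_t\ge b})_t$. It is nonincreasing in $b$.

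\subsection{A deterministic estimate}
Let $I$ be a large multiple of $20$, to be chosen in terms of $\bar\rho$. Constants that depend on it are written $C_I$. Put $i_0=0$ and $i_r=2^rI$ for $r\ge1$.

Fix $j\ge1$ and $L$ with $2^j<|L|\le2^{j+1}$. A block $V$ has \emph{stage} $r$ if its level is $j+i_r$, and then we write $p_V=p_V^{\,j+20i_r}$. Put
\[R_r=2^{j+21i_r/20},\qquad B_r=2^{-6i_r/5},\qquad\alpha_r=\alpha(19i_r).\]
These choices give
\begin{equation}\label{exponents}
B_rR_r/\alpha_r\le C2^{j-i_r/20}.
\end{equation}
For $V$ of stage $r$ define a weight in $[0,1]$ by
\[\theta_V(\gamma)=\begin{cases}
|p_V(\gamma,0)-p_V(\gamma,L)|,&r=0,\\[1mm]
\displaystyle\Big(1-\frac1{\alpha_rR_r}\sum_{R_r<b\le2R_r}\big(p_V(\gamma,b)+1-p_V(\gamma,-b)\big)\Big)_+,&r\ge1.
\end{cases}\]
Let $r\ge1$. If $|\gamma_t|\le R_r$ throughout $V$, then $\theta_V(\gamma)=1$. In the other direction,
\begin{equation}\label{support}
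\theta_V(\gamma)>0\ \Longrightarrow\ p_V(\gamma,2R_r)<\alpha_r\ \text{ and }\ p_V(\gamma,-2R_r)>1-\alpha_r.
\end{equation}
In that case $|\gamma_t|\le2R_r$ for more than half of the times in $V$, by Proposition \ref{trim}(1). Hence all $u$ with $\theta_V(\gamma-u)>0$ lie within distance $2R_r$ of a median of $\gamma|_V$.

Now fix $N\ge j+i_1$. Let $r^*=r^*(j)\ge1$ be the largest $r$ with $j+i_r\le N$, and let $\mathcal V_r$ be the set of blocks of stage $r$ in $[0,4^N)$. For integer sequences $\gamma,\gamma'$ and $V\in\mathcal V_r$ put
\[D_V=\begin{cases}\sum_{b\in\{0,L\}}|p_V(\gamma,b)-p_V(\gamma',b)|,&r=0,\\ B_r|\theta_V(\gamma)-\theta_V(\gamma')|,&r\ge1.\end{cases}\]
Let $\Lambda_V=1$ if $\theta_W(\gamma)\theta_W(\gamma')>0$ for all blocks $W\supset V$ of stages $r+1,\dots,r^*$, and let $\Lambda_V=0$ otherwise. Define
\[\mathcal E_{j,L}(\gamma,\gamma')=B_{r^*}\avg_{V\in\mathcal V_{r^*}}\big(\theta_V(\gamma)+\theta_V(\gamma')\big)+\sum_{r=0}^{r^*}\avg_{V\in\mathcal V_r}\Lambda_VD_V.\]

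\begin{proposition}\label{determ}
For all $N$, all integer sequences $\gamma,\gamma'$, and all $L_j$ with $2^j<|L_j|\le2^{j+1}$,
\[\sum_{j=1}^{N-i_1}2^{-j}\sum_{u\in\Z}\mathcal E_{j,L_j}(\gamma-u,\gamma'-u)\le C_I.\]
\end{proposition}
\begin{proof}
For each $j$, the first term of $\mathcal E$ contributes at most $C2^{-j}B_{r^*}R_{r^*}\le C2^{-i_{r^*}/20}$. This is summable in $j$, since $i_{r^*}>(N-j)/2$.

Fix $r$ and consider the terms of stage $r$. Write $\Lambda_V(u),D_V(u)$ for the values at $(\gamma-u,\gamma'-u)$. For each $V$ there is a set $J_V$ of at most $C_IR_r$ integers such that
\[\sum_u\Lambda_V(u)D_V(u)\le\frac{2B_r}{\alpha_r}\sum_{b\in J_V}|p_V(\gamma,b)-p_V(\gamma',b)|.\]
For $r\ge1$ this holds because only the $u$ within $2R_r$ of one of the two medians contribute, and each threshold $b$ is used by at most $2R_r$ values of $u$. For $r=0$ it holds because $\Lambda_V(u)=1$ for at most $CR_1$ values of $u$.

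Given $t\in[0,4^N)$ and $j$ with $r\le r^*(j)$, let $V$ be the block of level $j+i_r$ containing $t$. Call $j$ open at $t$ if $\Lambda_V(u)=1$ for some $u$. Put $K=j+20i_r$. Let $\Delta_j(t)$ be the number of $b$ such that $p_W^K(\gamma,b)\ne p_W^K(\gamma',b)$ for every block $W$ with $t\in W\subset V$. By Proposition \ref{trim}(2), the total contribution of stage $r$ is at most
\begin{equation}\label{charge}
\avg_{t}\sum_{j\text{ open at }t}2^{-j}\,\frac{4B_r}{\alpha_r}\min\{\Delta_j(t),\,C_IR_r\}.
\end{equation}

Let $j_1$ be the least index open at $t$, and let $j=j_1+d$ be open, with $d\ge10i_{r+1}$. Choose $r'$ with $d/4<i_{r'}\le d/2$. Then $r<r'\le r^*(j_1)$, and the block $W\ni t$ of level $j_1+i_{r'}$ is contained in the block $V$ associated with $j$. Since $j_1$ is open, there is one $u$ such that both $\gamma-u$ and $\gamma'-u$ have positive weight on $W$, regarded as a block of stage $r'$ for the index $j_1$.

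Moreover $K'=j_1+20i_{r'}>j+4d\ge K+400$. Put $R'=2^{j_1+21i_{r'}/20}$. By \eqref{support} and Proposition \ref{trim}(3), the numbers $p_W^K(\gamma,b)$ and $p_W^K(\gamma',b)$ are both $0$ for $b\ge u+2R'$, and both $1$ for $b\le u-2R'$. Therefore
\[\Delta_j(t)\le4R'\le4\cdot2^{j-d/3}.\]
For the at most $10i_{r+1}$ other open indices we use the bound $C_IR_r$. By \eqref{exponents}, the quantity \eqref{charge} is at most $C_I\,i_{r+1}2^{-i_r/20}$, which is summable in $r$.
\end{proof}

\subsection{Centered statistics}
Fix a typical $a$. From now on $j$ is large, and in particular $|\rho_k^n(a)|\le2\bar\rho|n|$ for $|n|\ge2^j$ and $k=1,2$. This subsection concerns a single path $w$. Put $\theta_V^k(w)=\theta_V(\pi_a^kw)$.

For $V$ of stage $0$ let $q_V(w)=p_V(w,0)(1-p_V(w,0))$. We have
\[c2^j\le\int q_V\,d\m\le C2^j.\]
The upper bound holds because $q_V=0$ unless $w$ visits $0$ during $V$. For the lower bound, start the walk in $[-2^{j+1},-2^j]$. With probability at least $c$ it is negative on the first quarter of $V$ and positive on the last quarter, and then $q_V\ge c$.

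For the same $V$, the numbers $\int(p_V(w,s)-p_V(w,s+1))\,d\m$ are nonnegative and depend only on the parity of $s$. The two values add up to $1$, because the sum over the starting point telescopes. Since $\rho_1^L$ and $\rho_2^L$ have the same sign and parity, we get
\begin{equation}\label{length}
\Big|\int\theta_V^k\,d\m-\frac{|\rho_k^L|}2\Big|\le1,\qquad\Big|\int\theta_V^1\,d\m-\int\theta_V^2\,d\m\Big|=\frac{|\chi_L|}2.
\end{equation}
Let $C_0=6\bar\rho$, and take $I$ so large that $4C_0R_{r-1}\le R_r$ for all $r\geq1$. For $V$ of any stage $r\ge0$,
\begin{equation}\label{mass}
\theta_V^k(w)\le2\avg_{t\in V}\one_{|w_t|\le C_0R_r},\qquad cR_r\le\int\theta_V^k\,d\m\le CR_r.
\end{equation}
For $r=0$ this follows from Proposition \ref{trim}(2) and \eqref{length}. For $r\ge1$ it follows from the remarks around \eqref{support} and from $R_r^2\ge|V|$.

Let $\clip(x,B)$ be the point of $[-B,B]$ nearest to $x$. Define $F_V^k(w)$ recursively by
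\[F_V^k=\begin{cases}q_V-m_0^k\theta_V^k&\text{at stage }0,\\ \clip(X_V^k,B_r\theta_V^k)-m_r^k\theta_V^k&\text{at stage }r\ge1.\end{cases}\]
Here $X_V^k$ is the average of $F_W^k$ over the blocks $W\subset V$ of stage $r-1$. The number $m_r^k=m_r^k(a,L)$ is chosen so that $\int F_V^k\,d\m=0$. It does not depend on $V$, since $\m$ is invariant under even time shifts.

For $r\ge1$ we have $|m_r^k|\le B_r$, and so $|F_V^k|\le2B_r\theta_V^k$. For $r=0$, \eqref{length} gives
\begin{equation}\label{signal}
0\le m_0^k\le C,\qquad c|\chi_L|\le2^j|m_0^1-m_0^2|\le C|\chi_L|.
\end{equation}

For $V$ of stage $r\ge1$, let $\mathcal B_V^k$ be the set of paths with $\theta_V^k<1$ or $|X_V^k|>B_r$. Outside this set no clipping takes place at $V$. Put $\eta=\sum_{r\ge1}2^{-i_r/10}$, which is at most $1$ and tends to $0$ as $I\to\infty$.

\begin{proposition}\label{rare}
If $V$ has stage $r\ge1$, $t\in V$ and $|s|\le R_r/2$, then
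\[\m(\{w_t=s\}\cap\mathcal B_V^k)\le C2^{-i_r/10}.\]
\end{proposition}
\begin{proof}
We may assume $s\equiv t\pmod 2$, so that the restriction of $\m$ to $\{w_t=s\}$ is the law of a two-sided walk. By Kolmogorov's inequality, $\theta_V^k<1$ has probability at most $C|V|/R_r^2=C2^{-i_r/10}$.

Let $n$ be the length of the blocks $W\subset V$ of stage $r-1$, and let $M$ be their number. Write $B=B_{r-1}$, $R=R_{r-1}$ and $\beta=R/\sqrt n\geq 1$. We have $|F_W^k|\le CB$, and $F_W^k=0$ unless $w$ visits $[-C_0R,C_0R]$ during $W$.

For even $x$, let $\PP_x$ be the law of the walk which is at $x$ at time $\min W$, and let $f(x)=\EE_xF_W^k$. Then
\[\sum_xf(x)=0,\qquad\sum_x\PP_x(F_W^k\ne0)\le CR,\qquad\sum_x|x||f(x)|\le CBR^2.\]
Condition on the walk up to time $\min W-dn$, where $d\ge1$. By these relations and \eqref{llt}, the conditional probability of $F_W^k\ne0$ is at most $C\beta/\sqrt d$. Likewise the conditional mean of $F_W^k$ is at most $CB\beta^2/d$ in absolute value.

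So if $W_1,W_2,\dots$ are the blocks to the right of the one containing $t$, then
\[|\EE F_{W_e}^kF_{W_{e+d}}^k|\le\frac{CB^2\beta^3}{(d+1)\sqrt e},\qquad e\ge1,\ d\ge0.\]
The blocks to the left are treated in the same way by reversing time. Summing, we obtain $\EE(X_V^k)^2\le CB^2\beta^3M^{-3/2}\log M$.

Put $\ell=i_r-i_{r-1}\ge i_r/2$. Then $M=4^\ell$, $\beta\le2^{\ell/20}$ and $B/B_r=2^{6\ell/5}$. Chebyshev's inequality bounds the probability of $|X_V^k|>B_r$ by $C\ell\,2^{-9\ell/20}\le C2^{-i_r/10}$.
\end{proof}

\begin{proposition}\label{centering}
We have
\[\sum_{r\ge1}R_r|m_r^1-m_r^2|\le C\eta|\chi_L|+C2^j\sum_{r\ge1}2^{-i_r/20}\epsilon_{j+21i_r/20}.\]
\end{proposition}
\begin{proof}
For $\lambda\colon\Z\to[0,\infty)$ write $O_V(\lambda)=\avg_{t\in V}\lambda(w_t)$, so that $\int O_V(\lambda)\,d\m\le\|\lambda\|_1$. Let $\iota_b$ be the indicator of the half-open interval between $\rho_1^b$ and $\rho_2^b$, so that $\|\iota_b\|_1=|\chi_b|$. Put $d_r=R_r|m_r^1-m_r^2|$.

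By Proposition \ref{trim}(2), at stage $0$ we have $|\theta_V^1-\theta_V^2|\le2O_V(\iota_L)$. At stage $r\ge1$ we have
\[B_r|\theta_V^1-\theta_V^2|\le O_V(\kappa_r),\qquad\kappa_r=\frac{2B_r}{\alpha_rR_r}\sum_{R_r<|b|\le2R_r}\iota_b.\]
By \eqref{exponents}, $\|\kappa_r\|_1\le C2^{j-i_r/20}\epsilon_{j+21i_r/20}$.

The function $\clip$ is $1$-Lipschitz in each variable. Using \eqref{mass} and \eqref{signal}, we obtain by induction functions $\lambda_r$ supported in $[-C_0R_r,C_0R_r]$ such that $|F_V^1-F_V^2|\le O_V(\lambda_r)$ at stage $r$, and
\begin{equation}\label{rec1}
\|\lambda_0\|_1\le C|\chi_L|,\qquad\|\lambda_r\|_1\le\|\lambda_{r-1}\|_1+2\|\kappa_r\|_1+Cd_r.
\end{equation}
For $r\geq1$ the function $X_V^k$ has integral zero, and so
\[m_r^k\int\theta_V^k\,d\m=\int\big(\clip(X_V^k,B_r\theta_V^k)-X_V^k\big)\,d\m.\]
The last integrand vanishes outside $\mathcal B_V^k$, and $\clip(x,B)-x$ is $1$-Lipschitz in each variable. Subtract the identities for $k=1,2$ and use \eqref{mass}, $|m_r^2|\le B_r$ and Proposition \ref{rare}. This gives
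\begin{equation}\label{rec2}
c\,d_r\le\int_{\mathcal B_V^1\cup\mathcal B_V^2}O_V(\lambda_{r-1})\,d\m+2\|\kappa_r\|_1\le C2^{-i_r/10}\|\lambda_{r-1}\|_1+2\|\kappa_r\|_1.
\end{equation}
By \eqref{rec1} and \eqref{rec2}, $\sup_r\|\lambda_r\|_1\le C(|\chi_L|+\sum_r\|\kappa_r\|_1)$. Insert this into \eqref{rec2} and sum over $r$.
\end{proof}

\subsection{The Dini condition}
\begin{proof}[Proof of Theorem \ref{thm:rate}, part (1)]
We now evaluate $F_V^k,X_V^k,\theta_V^k$ at the path $w^k$, where $w^1=w$ and $w^2=\Phi_aw$.

For $V$ of stage $r\ge1$, let $B=B_r\min\{\theta_V^1,\theta_V^2\}$. Choose $\Theta_V\in[0,1]$ with
\[\clip(X_V^1,B)-\clip(X_V^2,B)=\Theta_V(X_V^1-X_V^2).\]
We take $\Theta_V=0$ when $B=0$, and $\Theta_V=1$ when $w^1\notin\mathcal B_V^1$ and $w^2\notin\mathcal B_V^2$. Then
\[F_V^1-F_V^2=\Theta_V(X_V^1-X_V^2)+(m_r^2-m_r^1)\theta_V^1+e_V,\qquad|e_V|\le CD_V,\]
where $D_V$ is evaluated at $(\gamma^1,\gamma^2)$. The same holds at stage $0$ without the first term, because $p_V(w^k,0)=p_V(\gamma^k,0)$.

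For $V\in\mathcal V_r$, let $\Pi_V$ be the product of the $\Theta_W$ over the blocks $W\supset V$ of stages $r+1,\dots,r^*$. Note that $\Pi_V\le\Lambda_V$. Iterating the last identity gives
\[\avg_{V\in\mathcal V_{r^*}}(F_V^1-F_V^2)=\sum_{r=0}^{r^*}\avg_{V\in\mathcal V_r}\Pi_V\big((m_r^2-m_r^1)\theta_V^1+e_V\big).\]
Since $|F_V^k|\le2B_{r^*}\theta_V^k$ at stage $r^*$, it follows that
\begin{equation}\label{key}
|m_0^1-m_0^2|\avg_{V\in\mathcal V_0}\Pi_V\theta_V^1\le\sum_{r=1}^{r^*}|m_r^1-m_r^2|\avg_{V\in\mathcal V_r}\theta_V^1+C\mathcal E_{j,L}(\gamma^1,\gamma^2).
\end{equation}

Let $V\in\mathcal V_0$ and $t\in V$. By \eqref{close}, Proposition \ref{rare}, and the fact that $\Phi_a$ preserves $\m$,
\[\m(|w_t^1|\le C_02^j,\ \Pi_V\ne1)\le o(2^j)+C\eta2^j,\]
uniformly in $t$, $L$ and $N$. By \eqref{mass} we conclude that $\int\Pi_V\theta_V^1\,d\m\ge c2^j$, provided that $I$ is large and $j\ge j_0(a)$.

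Integrate \eqref{key}, and apply \eqref{mass}, \eqref{signal} and Proposition \ref{centering}. For large $I$ the term $C\eta|\chi_L|$ is absorbed by the left side. After summing over $L$ we obtain, for $j_0\le j\le N-i_1$,
\[\epsilon_j\le C\sum_{r\ge1}2^{-i_r/20}\epsilon_{j+21i_r/20}+CH_{j,N}(a),\qquad H_{j,N}(a)=4^{-j}\sum_L\int\mathcal E_{j,L}(\gamma^1,\gamma^2)\,d\m.\]
Fix $I$ so large that also $C\sum_{r\geq1}2^{-i_r/20}\le1/2$. The numbers $\epsilon_j$, $j\ge j_0$, are bounded by a constant. So shifting a finite range of summation by $21i_r/20$ increases their sum by at most $Ci_r$. Hence
\[\frac12\sum_{j=j_0}^{N-i_1}\epsilon_j\le C_I+C\sum_{j=1}^{N-i_1}H_{j,N}(a).\]
By \eqref{transport} and Proposition \ref{determ}, the $\mu_0$-integral of the last sum is bounded independently of $N$. By Fatou's lemma its lower limit as $N\to\infty$ is finite almost everywhere. Thus $\sum_j\epsilon_j<\infty$ almost everywhere.
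\end{proof}

\section{Proof of Theorem \ref{thm:rate}, part (2)}
Fix a tower pair satisfying \eqref{dini}. Both $\hT_1$ and $\hT_2$ have entropy $\log2$. By Proposition \ref{cancel} it suffices to prove $\hT_1\times\mathbf B\cong\hT_2\times\mathbf B$.

We regard $\hT_k$ as the shift on trajectories $(x_t)_{t\in\Z}$ of the stationary Markov chain on $X_k$ that applies $T_k$ or $T_k^{-1}$ with equal probabilities. We call it chain $k$. We will extract from both chains a record of their positions at certain random times, with the same law for $k=1,2$. The rest of the trajectory will be encoded by independent uniform variables.

\subsection{Partial matchings of the fibers}
For $l\ge0$ choose a subset of $A$ whose return times under $U$ lie in $[2^l,2^{l+1}]$. It cuts each $U$-orbit into segments. The anchor of a segment is its first point at which $n\mapsto\chi_n$ takes its lower median value on the segment. This does not depend on the origin chosen in the orbit.

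For consecutive anchors $a$ and $U^na$ define
\[\phi_l(T_1^sa)=T_2^sa,\qquad0\le s<\min\{\rho_1^n(a),\rho_2^n(a)\}.\]
Since the roofs have equal means, $\phi_l$ is a measure preserving bijection between a subset of $X_1$ and a subset of $X_2$. The points of these subsets are called $l$-matched.

For any $a\in A$, if $T_1^sa$ is $l$-matched, write $\phi_l(T_1^sa)=T_2^{s+c_l(s)}a$. Put
\[e_l(a)=4^{-l}\sum_n|\chi_n(a)|(1+2^{-l}|n|)^{-3}.\]
Since $\sum_l4^{-l}(1+2^{-l}|n|)^{-3}\le Cn^{-2}$, condition \eqref{dini} gives $\sum_le_l<\infty$ almost everywhere.

\begin{proposition}\label{offset}
The numbers $c_l(s)$ are even. For $u\ge1$, at most $Cu^32^le_l$ of the points $T_1^sa$ with $|s|\le u2^l$ are not $l$-matched. For the others $|c_l(s)|\le Cu^32^le_l$.
\end{proposition}
\begin{proof}
Let $U^na$ and $U^{n'}a$ be consecutive anchors. Between them $c_l=\chi_n$, and at most $|\chi_n|+|\chi_{n'}|$ points are not matched. By the choice of anchors, $|\chi_n|$ is at most twice the average of $|\chi|$ on its segment. All segments involved lie in $[-9u2^l,9u2^l]$. So the sum of $|\chi_n|$ over their anchors is at most $2^{1-l}\sum_{|n|\le9u2^l}|\chi_n|\le Cu^32^le_l$.
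\end{proof}
The same statement holds with the two towers exchanged.

\subsection{Accepted intervals}
Realize $\mathbf B$ as the product of a copy of itself, called the marker system, and of independent uniform variables $\xi_{t,j}\in[0,1]$, $t\in\Z$, $j\ge0$.

Put $M_0=\Z$. Let $M_j$ be a maximal $4^j$-separated subset of $M_{j-1}$, chosen as a measurable equivariant function of the marker system. This is possible in every aperiodic system, by exhaustion. By induction the gaps of $M_j$ lie in $[4^j,3\cdot4^j]$. Also $\PP(t\in M_j)\le4^{-j}$, so each $t$ has a finite rank, the largest $j$ with $t\in M_j$.

A $j$-interval is a closed interval between consecutive points of $M_j$. For $j\ge1$, its nodes are the points of $M_{j-1}$ in it; there are at most $13$. The $j$-intervals $J_j\supset[0,1]$ increase to the whole line.

If $t$ has rank $l$, we call a state at time $t$ matched when it is $l$-matched, and we identify such states of the two chains through $\phi_l$.

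Consider a $j$-interval $J=[t,t']$, $j\ge1$, with matched states at its endpoints. Let $\beta_J^k$ be the conditional law, for chain $k$, of the states at the interior nodes given the states at the endpoints. It has finite support. We set it to zero if chain $k$ cannot join the two endpoint states. Let
\[\beta_J=\min\{\beta_J^1,\beta_J^2\}\]
on configurations of matched states, and let $\beta_J=0$ on other configurations.

In the system $\hT_k\times\mathbf B$, we say that $J$ is \emph{accepted} if its endpoint states are matched and $\xi_{t,j}<\beta_J/\beta_J^k$, the ratio being evaluated at the actual states. All other intervals are rejected. This includes the $0$-intervals, for which we put $\beta_J=0$.

\begin{proposition}\label{accept}
For $k=1,2$, almost surely $J_j$ is accepted for all large $j$. Moreover, consider the joint law of the marker system and of the states at the endpoints of $J_j$. With matched states identified, the total variation distance between these laws for $k=1$ and $k=2$ tends to zero.
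\end{proposition}
\begin{proof}
By symmetry take $k=1$. Condition on a typical $x_0$, let $a$ be the base of its column, and write $x_t=T_1^{w_t}a$. Put
\[Z_j=1+2^{-j}\max_{|t|\le3\cdot4^j}|w_t|.\]
Let $\kappa_{j,l}(s)=2^{-j}|c_l(s)|$ if $T_1^sa$ is $l$-matched, and $\kappa_{j,l}(s)=1$ otherwise. Let $\zeta_j$ be the sum of $\kappa_{j,\operatorname{rank}(t)}(w_t)$ over the nodes $t$ of $J_j$.

Let $\ell_j(s)$ be the number of visits to $s$ at times $|t|\le3\cdot4^j$. For $2^j\ge|w_0|$, the Cauchy--Schwarz inequality, the strong Markov property and the Gaussian tail of the maximum give $\EE[Z_j\ell_j(s)]\le C2^je^{-|s|/2^j}$. The markers are independent of the walk, so Proposition \ref{offset} yields
\[\EE[Z_j\zeta_j]\le C\sum_{l\ge j-1}4^{-l}\sum_s\kappa_{j,l}(s)2^je^{-|s|/2^j}\le C\sum_{l\ge j-1}2^{j-l}e_l(a).\]
Therefore $\sum_jZ_j\zeta_j<\infty$ almost surely. Also $Z_j\le j$ for large $j$.

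For large $j$, then, all nodes of $J_j$ carry matched states. Two nodes are at a distance comparable to $4^j$. The displacement of chain $1$ between them is at most $2^{j+1}Z_j$. The displacement between the corresponding states of chain $2$ differs from it by an even number of size at most $2^j\zeta_j$. By \eqref{ratio}, the logarithm of the ratio of the two transition probabilities is at most $CZ_j\zeta_j$ in absolute value.

Now $\beta_{J_j}^k$ is a product of at most $12$ transition probabilities divided by another one. So, given the chain and the markers, $J_j$ is rejected with probability at most $CZ_j\zeta_j$. The Borel--Cantelli lemma gives the first assertion.

Given the markers, the law of the two endpoint states has the transition probability as its density with respect to $\mu_k$ times counting measure on the orbit. The identification preserves this reference measure. We have just shown that the ratio of the two densities tends to $1$ in probability. This gives the second assertion.
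\end{proof}

\subsection{The isomorphism}
\begin{proof}[Proof of Theorem \ref{thm:rate}, part (2)]
Call an interval terminal if it is rejected and all larger intervals containing it are accepted. By Proposition \ref{accept} and stationarity, the terminal intervals tile the line. Their endpoints carry matched states.

The \emph{record} consists of the point of the marker system, this tiling, and the states at its endpoints. Through the identification of matched states, it takes values in the same space for $k=1,2$. The \emph{filling} of a terminal interval $[t,t']$ is the family $(x_s,(\xi_{s,j})_{j\ge0})_{t\le s<t'}$. The record and the fillings together determine the point of $\hT_k\times\mathbf B$.

We first compute the law of the local record, obtained in the same way inside $J_n$ by ignoring the intervals larger than $J_n$. Condition on the marker system and on matched states at the endpoints of $J_n$. Reveal the intervals from large to small, stopping at each rejected one. By the Markov property, the probability of a given local record is
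\begin{equation}\label{record}
\prod_{J\text{ accepted}}\beta_J(\text{states at the interior nodes of }J)\prod_{J\text{ terminal}}(1-\|\beta_J\|_1),
\end{equation}
where the products run over the revealed intervals. This expression does not depend on $k$.

Given the local record, the fillings are independent, again by the Markov property. For a terminal interval $[t,t']$ other than the leftmost one, the law of the filling is as follows. The trajectory is a bridge of chain $k$ and the variables $\xi_{s,j}$ are independent and uniform, subject to two conditionings: $[t,t']$ is rejected, and $\xi_{t,j}<\beta_J/\beta_J^k$ for each larger $j$-interval $J$ starting at $t$.

This law is a measurable and equivariant function of the record, and does not involve $n$. It has no atoms, since $\xi_{t,0}$ is unconstrained. Choose an isomorphism of probability spaces from it to $[0,1]^{t'-t}$ with Lebesgue measure, depending measurably on the law after $t$ is translated to $0$.

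Use these isomorphisms to replace each filling by $t'-t$ numbers, written at the times $t,\dots,t'-1$. Together with the record, this defines an equivariant map $\Psi_k$ on $\hT_k\times\mathbf B$, with a target space that does not depend on $k$.

Fix a finite window of times. With probability tending to $1$ as $n\to\infty$, all $J_j$ with $j\ge n$ are accepted, and the window lies in $J_n$ and avoids its leftmost terminal interval. The output of $\Psi_k$ in the window then agrees with that of the local construction. In particular every filling can almost surely be decoded, so $\Psi_k$ is injective on a set of full measure.

In the local construction, the numbers written are independent and uniform given the local record. By \eqref{record} and Proposition \ref{accept}, the total variation distance between the laws of the local records for $k=1$ and $k=2$ tends to zero. So $\Psi_1$ and $\Psi_2$ have the same image measure, and $\Psi_2^{-1}\Psi_1$ is an isomorphism from $\hT_1\times\mathbf B$ to $\hT_2\times\mathbf B$. Proposition \ref{cancel} gives $\hT_1\cong\hT_2$.
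\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity follows from Theorem \ref{thm:rigid} and part (1) of Theorem \ref{thm:rate}. Sufficiency follows from part (2) and the flip.
\end{proof}

\section{Examples}\label{sec:examples}
We first show that equal fiber entropy is not sufficient for isomorphism, even for $K$ fibers.
\begin{example}
Let $T_1$ be the uniform Bernoulli shift on two symbols, and let $T_2=S\rtimes_\tau T_1$ be Kalikow's system. Both are $K$-automorphisms of entropy $\log2$. The first is loosely Bernoulli and isomorphic to its inverse, while the second is not loosely Bernoulli \cite{Ka}. By Corollary \ref{cor}, $S\rtimes_\tau T_1$ and $S\rtimes_\tau T_2$ are not isomorphic.
\end{example}

Next we show that flip isomorphism is not necessary, in contrast with \cite{CV26}.
\begin{example}\label{ex:three}
Let $U$ be the uniform Bernoulli shift on eight symbols. Let $\rho_1$ be $1$ when the zero coordinate is one of the first four symbols and $5$ otherwise, and let $\rho_2=3$. This is a tower pair. Since $\int|\chi_n|\,d\mu_0\le2\sqrt{|n|}$, it satisfies \eqref{dini}.

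The tower $U^{\rho_1}$ is a mixing finite state Markov shift of entropy $\log2$. It is therefore isomorphic to the uniform Bernoulli shift on two symbols \cite{FO}. The tower $U^{\rho_2}$ has the eigenvalue $e^{2\pi i/3}$. By Theorem \ref{thm:main}, $S\rtimes_\tau U^{\rho_2}$ is isomorphic to Kalikow's system. So the skew product does not remember whether its fiber is Bernoulli, $K$, or weakly mixing.
\end{example}

A small modification gives continuum many such fibers.
\begin{example}
In Example \ref{ex:three}, replace $U$ by its product $U_\alpha$ with the rotation by an irrational $\alpha$, and keep the roofs. Condition \eqref{dini} still holds. The tower $U_\alpha^{\rho_1}$ is an ergodic circle extension of a Bernoulli shift.

It is also weakly mixing. Indeed, expand an eigenfunction with eigenvalue $\lambda$ in a Fourier series along the circle. For some $k\in\Z$ the function $\lambda^{\rho_1}e^{-2\pi ik\alpha}$ is then a multiplicative coboundary for $U$. It depends on a single coordinate of an i.i.d.\ process, so it equals $1$. Thus $\lambda=\lambda^5=e^{2\pi ik\alpha}$, which forces $\lambda=1$.

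A weakly mixing isometric extension of a Bernoulli shift is Bernoulli \cite{Ru}. Hence $S\rtimes_\tau U_\alpha^{\rho_2}$ is isomorphic to Kalikow's system for every irrational $\alpha$. The fiber $U_\alpha^{\rho_2}$ has the eigenvalue $e^{2\pi i\alpha/3}$, and each automorphism has only countably many eigenvalues. So these fibers lie in continuum many flip isomorphism classes.
\end{example}

\begin{thebibliography}{99}
\bibitem{Aa} J. Aaronson. Relative complexity of random walks in random sceneries. \emph{Ann. Probab.} 40 (2012).
\bibitem{AK} J. Aaronson and M. Keane. Isomorphism of random walks. \emph{Israel J. Math.} 87 (1994).
\bibitem{AS} R. Adler and P. Shields. Skew products of Bernoulli shifts with rotations, I and II. \emph{Israel J. Math.} 12 (1972) and 19 (1974).
\bibitem{Au14} T. Austin. Scenery entropy as an invariant of RWRS processes. arXiv:1405.1468.
\bibitem{Au18} T. Austin. Measure concentration and the weak Pinsker property. \emph{Publ. Math. IH\'ES} 128 (2018).
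\bibitem{Ba} K. Ball. Entropy and $\sigma$-algebra equivalence of certain random walks on random sceneries. \emph{Israel J. Math.} 137 (2003).
\bibitem{CV25} N. Carrasco-Vargas. Topological slow entropy, sequence entropy, and generalized $[T,T^{-1}]$ systems. arXiv:2506.17932.
\bibitem{CV26} N. Carrasco-Vargas. Isomorphisms and slow entropy of deterministic $[T,T^{-1}]$ systems. arXiv:2609.13589.
\bibitem{FO} N. Friedman and D. Ornstein. On isomorphism of weak Bernoulli transformations. \emph{Adv. Math.} 5 (1970).
\bibitem{HHR} D. Heicklen, C. Hoffman, and D. Rudolph. Entropy and dyadic equivalence of random walks on a random scenery. \emph{Adv. Math.} 156 (2000).
\bibitem{Ka} S. Kalikow. $T,T^{-1}$ transformation is not loosely Bernoulli. \emph{Ann. of Math.} 115 (1982).
\bibitem{KS} M. Keane and M. Smorodinsky. Bernoulli schemes of the same entropy are finitarily isomorphic. \emph{Ann. of Math.} 109 (1979).
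\bibitem{KMT} J. Koml\'os, P. Major, and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975).
\bibitem{Or} D. Ornstein. Bernoulli shifts with the same entropy are isomorphic. \emph{Adv. Math.} 4 (1970).
\bibitem{ORW} D. Ornstein, D. Rudolph, and B. Weiss. Equivalence of measure preserving transformations. \emph{Mem. Amer. Math. Soc.} 37, no. 262 (1982).
\bibitem{Ru} D. Rudolph. Classifying the isometric extensions of a Bernoulli shift. \emph{J. Analyse Math.} 34 (1978).
\bibitem{Si} Ya. Sinai. Weak isomorphism of transformations with invariant measure. \emph{Amer. Math. Soc. Transl.} (2) 57 (1966).
\bibitem{Th75} J.-P. Thouvenot. Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli. \emph{Israel J. Math.} 21 (1975).
\bibitem{Th08} J.-P. Thouvenot. Two facts concerning the transformations which satisfy the weak Pinsker property. \emph{Ergodic Theory Dynam. Systems} 28 (2008).
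\end{thebibliography}
\end{document}
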